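\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathcal{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\LL}{LL}
\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title[Discrete series extended types]{The Breuil--M\'ezard conjecture for discrete series extended types}
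\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11F80, 11F33}

\begin{document}

\begin{abstract}
Let $p>2$ and let $K$ be a finite extension of $\Q_p$. We prove a Breuil--M\'ezard formula for the potentially semi-stable deformation rings of fixed discrete series extended type, in any dimension and for any regular Hodge--Tate weights. In dimension $2$ this proves a conjecture of Rozensztajn. As an application, we compute the difference between the multiplicities attached to two conjugate extended types.
\end{abstract}

\maketitle

\section{Introduction}

Let $p>2$ be a prime, $K$ a finite extension of $\Q_p$, and $\bar\rho$ a continuous representation of $G_K$ of dimension $n$ in characteristic $p$. The Breuil--M\'ezard conjecture (\cite{BM}, \cite{EG14}) describes the special fiber of the rings of \cite{Kis08}, which classify the potentially semi-stable lifts of $\bar\rho$ with given Hodge--Tate weights and inertial type. When the Weil--Deligne representation of the lifts is a discrete series parameter, one can prescribe this parameter itself. Such an \emph{extended type} selects some of the irreducible components of the usual ring with fixed determinant, an idea that goes back to \cite{BCDT}. The Breuil--M\'ezard conjecture does not say how the multiplicity is shared among the extended types.

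For $n=2$, Rozensztajn \cite{Roz} answered this question in two situations. Call $\bar\rho$ exceptional if it is a twist of an extension of the trivial character by the cyclotomic character. She treats $K=\Q_p$ (with $p\geq5$ if $\bar\rho$ is exceptional), and general $K$ when the Hodge--Tate weights are $(0,1)$ and $\bar\rho$ is not exceptional. She conjectures that her formula holds for all $K$, all $\bar\rho$ and all regular weights \cite[Conjecture 3.5.13]{Roz}. We prove this conjecture and its analogue in every dimension.

Let $D$ be a central division algebra of degree $n$ over $K$. A weight $\lambda$ and a discrete series extended type $\tau$ define a finite-dimensional locally algebraic representation $\Sigma$ of $D^\times$. They also define a quotient $R(\Sigma)$ of the framed deformation ring $R^\square$ of $\bar\rho$. Let $Z(\Sigma)$ be the cycle of its special fiber. Our main result is the following (see Theorem \ref{main}).

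\begin{theo*}
Let $p>2$, and let $K$, $n$ and $\bar\rho$ be arbitrary. There is a unique family of effective cycles $Z_\gamma$, indexed by the irreducible representations $\gamma$ of $D^\times$ over $\bar\F_p$, such that for every $\Sigma$ with unitary central character
\[
Z(\Sigma)=\sum_\gamma\,[\bar\Sigma:\gamma]\,Z_\gamma .
\]
\end{theo*}

Taking Hilbert--Samuel multiplicities with $n=2$ gives the conjecture (Corollary \ref{conj}). As in \cite{Roz}, we do not treat $p=2$.

For inertial types, formulas in terms of $\O_D^\times$ were deduced from the Breuil--M\'ezard conjecture for $\GL_n$ by Gee and Geraghty \cite{GG} for $n=2$, and by Dotto \cite{Dot} for all $n$. The proofs in \cite{Roz} rest on \cite{GG} and on the cases of that conjecture established in \cite{Kis09a}, \cite{Pas}, \cite{HT15} and \cite{GK}. More recent results for inertial types include generic tame types \cite{LLLM}, minimal regular weight for $n=3$ \cite{BLL}, and a topological form of the conjecture for $n=2$ \cite{EGPZ}. We use no case of the conjecture as an input.

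Our proof uses patching, following \cite{Kis09a}, and has two other ingredients. The first is a transfer from the subgroups of $\GL_n(K)$ that are compact modulo the center to $D^\times$. It is built from pseudo-coefficients and is compatible with reduction modulo $p$. The second is local: after a finite extension of $K$, generic representations with the same Hodge--Tate weights and the same Frobenius semi-simple Weil--Deligne representation lie on the same component. To prove this we join their Breuil--Kisin modules by families that need not come from representations of $G_K$. This step adapts Kisin's use of local models and chains of rational curves \cite{Kis09b}, and the point of view of Hodge--Pink structures \cite{GL}. We then approximate these families by semi-stable ones, using Colmez's theorem that $\bar K$ is dense in $B_{dR}^+$. Such density statements play a similar part in Ponsinet's work on universal norms.

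\subsection{Plan of the article}
Section \ref{galois} defines the rings. Section \ref{mult} states the main theorem and constructs the transfer. Section \ref{local} contains the local argument and Section \ref{global} the results on automorphic forms. We prove the theorem in Section \ref{proof}, and return to dimension $2$ in Section \ref{appli}.

\subsection{Notation}
Let $\varpi_K$ be a uniformizer of $K$ and $q$ the order of its residue field. The coefficient field $E\subset\bar\Q_p$ is finite over $\Q_p$, with ring of integers $\O$, uniformizer $\varpi$ and residue field $\F$. We enlarge it freely. Points and irreducible components in characteristic $0$ are taken over $\bar\Q_p$, and cycles in characteristic $p$ over $\bar\F_p$. We fix an isomorphism $\bar\Q_p\simeq\mathbb C$.

Our normalizations are those of \cite{Roz}. The cyclotomic character $\eps$ has Hodge--Tate weight $1$ and reduction $\omega$. Uniformizers correspond to geometric Frobenius elements, the unramified character $\unr(a)$ sends them to $a$, and $\|\cdot\|=\unr(q^{-1})$. Characters of $K^\times$ are viewed as characters of $\GL_n(K)$ and $D^\times$ through the reduced norm. A \emph{small twist} is a twist by $\unr(a)$ with $a\in\bar\Z_p$ reducing to $1$. We write $n_p$ for the largest power of $p$ dividing $n$.

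\section{Discrete series extended types and deformation rings}\label{galois}

\subsection{Extended types and representations of $D^\times$}
A discrete series extended type is a Weil--Deligne representation $\tau=\mathrm{Sp}_m(\tau_0)$ of dimension $n$, with $\tau_0$ irreducible. We call $m$ its \emph{length}. It is determined by the underlying representation of $W_K$. Put $\LL(\pi)=\mathrm{rec}(\pi)\otimes\|\cdot\|^{(n-1)/2}$, with $\mathrm{rec}$ as in \cite{HT01}. Let $\pi_{D,\tau}$ be the Jacquet--Langlands transfer of $\LL^{-1}(\tau)$ to $D^\times$.

A weight is a family of integers $\lambda=(\lambda_{\kappa,1}\geq\dots\geq\lambda_{\kappa,n})$ indexed by the embeddings $\kappa:K\to E$. Let $V_\lambda$ be the algebraic representation of highest weight $\lambda$, of $\GL_n(K)$ or of $D^\times$. A de Rham representation has weight $\lambda$ if its Hodge--Tate weights are the $\lambda_{\kappa,j}+n-j$.

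A \emph{type} is a representation $\Sigma=\pi_{D,\tau}\otimes V_\lambda$ whose central character $\psi_\Sigma$ takes values in $\bar\Z_p^\times$. It has a stable lattice, and we write $\bar\Sigma$ for its semi-simplified reduction. A representation $\rho$ of $G_K$ \emph{has type $\Sigma$} if it is de Rham of weight $\lambda$ and $\WD(\rho)\simeq\tau$. By Schur's lemma it suffices to have $\WD(\rho)^{F\text{-ss}}\simeq\tau$. In this case $\det\rho=\psi_\Sigma\,\eps^{n(n-1)/2}$.

\subsection{Deformation rings}\label{defrings}
Put $d=n^2+[K:\Q_p]n(n-1)/2$. For $L/K$ finite, let $R^{\lambda,L}$ be the reduced $\O$-flat quotient of $R^\square$ classifying the lifts of weight $\lambda$ that are semi-stable over $L$. By \cite{Kis08} it is zero or equidimensional of dimension $d+1$, and the Weil--Deligne representation varies algebraically over $R^{\lambda,L}[1/p]$.

We call $\rho$ \emph{generic} if there is no non-zero map $\WD(\rho)\to\WD(\rho)\otimes\|\cdot\|$ over any finite extension of $K$. Such points are regular points of $R^{\lambda,L}[1/p]$ \cite[Theorem D]{All}. We call $\rho$ \emph{tempered} if $\LL^{-1}(\WD(\rho)^{F\text{-ss}})$ is essentially tempered. Tempered points are generic.

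Let $\spec R(\Sigma)$ be the reduced closure in $\spec R^\square$ of the points of type $\Sigma$, and $\spec\tilde R(\Sigma)$ that of their small twists. Let $Z(\Sigma)$ and $\tilde Z(\Sigma)$ be the cycles of $R(\Sigma)/\varpi$ and $\tilde R(\Sigma)/\varpi$. Let $z\in R^\square$ be the value at $\varpi_K$ of $\eps^{-n(n-1)/2}\det\rho^{\mathrm{univ}}$. Finally, let $s(\Sigma)$ be the proportion of the $n_p$-th roots of unity $\zeta$ such that $\tau\otimes\unr(\zeta)\simeq\tau$. It is $1$ if $p\nmid n$.

\begin{lemm}\label{twist}
Suppose that $\psi_\Sigma(\varpi_K)=1$, that $R(\Sigma)\neq0$, and that $\tau$ is trivial on $I_L$.
\begin{enumerate}
\item $\spec\tilde R(\Sigma)$ is a union of irreducible components of $\spec R^{\lambda,L}$. A tempered point lies on it if and only if it is a small twist of a point of type $\Sigma$.
\item $R(\Sigma)$ is equidimensional of dimension $d$. The divisor $z=1$ meets $\tilde Z(\Sigma)$ properly, and $Z(\Sigma)=s(\Sigma)\,\mathrm{div}(z-1)\cdot\tilde Z(\Sigma)$.
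\end{enumerate}
\end{lemm}

\begin{proof}
Twisting by $\unr(a)$ defines a map $\mathrm{tw}:\spec R(\Sigma)[[a-1]]\to\spec R^\square$ with $z\mapsto a^n$. It is therefore finite, with image $\spec\tilde R(\Sigma)$. The traces of $W_K$ are constant on $\spec R(\Sigma)[1/p]$. So at every point of $\tilde R(\Sigma)[1/p]$ the semi-simplified Weil representation is that of a small twist of $\tau$. An essentially tempered representation is determined by its supercuspidal support, which gives the second assertion of (1).

Let $x$ be a small twist of a point of type $\Sigma$, and $\CC$ a component of $\spec R^{\lambda,L}$ through $x$. The inertial type is constant on $\CC[1/p]$, and $N^{m-1}\neq0$ on a dense open subset. The points of this subset have as Weil--Deligne representation an unramified twist of $\tau$. After a small twist making $z=1$, they have type $\Sigma\otimes\unr(\zeta)$ with $\zeta^n=1$. Hence $\CC\subset\spec\tilde R(\Sigma\otimes\unr(\zeta))$ for one such $\zeta$. Looking at $x$, we see that $\tau\otimes\unr(\zeta)$ is a small twist of $\tau$. This proves (1).

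In characteristic $0$ the fibers of $\mathrm{tw}$ are the orbits of a free action of the stabilizer of $\tau$ in $\mu_{n_p}$. So the source is equidimensional, and its fundamental cycle pushes forward to $n_ps(\Sigma)$ times that of $\tilde R(\Sigma)$. Intersect with $\varpi=0$ and then with $z=1$. As $a^n-1$ vanishes to order $n_p$ in $\F[[a-1]]$, the projection formula gives (2).
\end{proof}

\section{Multiplicities}\label{mult}

For a group $J$, let $\R(J)$ be the Grothendieck group of its finite-dimensional smooth representations over $\bar\F_p$. All our irreducible representations in characteristic $p$ are of this kind.

\subsection{Representations of $D^\times$ in characteristic $p$}
Let $\varpi_D$ be a uniformizer of $D$. An irreducible representation $\gamma$ of $D^\times$ factors through $D^\times/(1+\varpi_D\O_D)=T\rtimes\Z$, where $T\subset D^\times$ is cyclic of order $q^n-1$. By Clifford theory it is induced from a character of $T\rtimes r\Z$ whose restriction to $T$ has exactly $r$ conjugates, and $r\mid n$. Inducing the Teichm\"uller lift of this character gives a type $\Sigma_\gamma$ of weight $0$ with $\bar\Sigma_\gamma=\gamma$.

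\begin{lemm}\label{exists}
Let $m\mid n$, let $\lambda$ be a weight, and let $K'/K$ be a finite extension whose ramification index $e$ is divisible by $n(q-1)$. There is a type $\Sigma'$ over $K'$, of length $m$ and of the weight induced by $\lambda$, which is trivial on a given uniformizer of $K'$ and whose reduction contains the trivial representation.
\end{lemm}

\begin{proof}
In this proof $D$ and $T$ are relative to $K'$. An irreducible $\gamma$ with a $T$-fixed vector is an unramified character. As we can twist, it suffices to find $T$-fixed vectors in $V_\lambda$ and in some $\pi_{D,\tau}$ of length $m$.

The restriction of $V_\lambda$ to $T$ is a tensor product of factors $V_{\lambda_\kappa}^{\otimes e}$, one for each extension of each $\kappa$ to the maximal unramified subextension of $K'/K$. Adding the cyclic permutations of $\lambda_\kappa$, we see that each factor has the weight $\det^{e|\lambda_\kappa|/n}$, where $|\lambda_\kappa|=\sum_j\lambda_{\kappa,j}$. For fixed $\kappa$, the product of these characters of $T$ is the $(e|\lambda_\kappa|/n)$-th power of the norm to $\mu_{q-1}$. It is therefore trivial.

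If $m=n$, take $\pi_{D,\tau}$ trivial. If $m<n$, there are infinitely many supercuspidal representations of $\mathrm{PGL}_{n/m}(K')$. This gives an infinite sequence of distinct characters $\chi_j$ of the compact group $D^\times/K'^\times$, attached to parameters of length $m$. Let $s\neq1$ be an element of this group and $\mu_s$ the invariant probability measure on its conjugacy class. As $\mathrm{PGL}_n$ is simple, the product map on $k$ copies of this class is dominant for large $k$, hence submersive outside a null set. So $\mu_s^{*k}$ has an integrable density. It acts on the $j$-th representation by the scalar $(\chi_j(s)/\chi_j(1))^k$, which tends to $0$ by the Riemann--Lebesgue lemma. Hence $\sum_{s\in T}\chi_j(s)\neq0$ for large $j$.
\end{proof}

\subsection{The multiplicity formula}
\begin{theo}\label{main}
Let $p>2$ and let $\bar\rho:G_K\to\GL_n(\F)$ be continuous. Put $Z_\gamma=Z(\Sigma_\gamma)$. Then for every type $\Sigma$,
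\[
Z(\Sigma)=\sum_\gamma[\bar\Sigma:\gamma]\,Z_\gamma,
\qquad
e(R(\Sigma)/\varpi)=\sum_\gamma[\bar\Sigma:\gamma]\,e(Z_\gamma).
\]
\end{theo}

Here $e$ is the Hilbert--Samuel multiplicity, and the second formula follows from the first. Taking $\Sigma=\Sigma_\gamma$ shows that no other family of cycles satisfies the formula.

\subsection{Transfer to the division algebra}\label{transferpar}
Let $(K_v,\varpi_v,D_v)$ be a finite family of $p$-adic fields, each with a uniformizer and a division algebra of degree $n$. Put
\[
G=\prod_v\GL_n(K_v)/\varpi_v^\Z,\qquad\G=\prod_vD_v^\times/\varpi_v^\Z.
\]
Let $H\subset G$ be the subgroup on which the valuations of all the determinants are divisible by $n_p$. An \emph{additive system} is a family of homomorphisms $\theta_J$ from $\R(J)$ to a fixed $\bar\Q_p$-vector space, for $J\subset H$ compact open, compatible with induction and with conjugation by $G$.

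Let $\Sigma=\otimes\Sigma_v$ be a product of types that factors through $\G$, and put $s(\Sigma)=\prod s(\Sigma_v)$. Twisting the smooth and algebraic factors by inverse unramified characters, we write $\Sigma=\pi_D\otimes V$ with both factors trivial on the $\varpi_v$. Then $V$ is also a representation of $G$. Let $\pi$ be the transfer of $\pi_D$ to $G$.

\begin{prop}\label{transfer}
To each such $\Sigma$ one can attach finitely many compact open subgroups $J_k\subset H$, irreducible smooth representations $\sigma_k$ of $J_k$, and scalars $c_k$, with the following properties.
\begin{enumerate}
\item Let $\pi'$ be an irreducible tempered representation of $G$. Then the sum $\sum_kc_k\dim\Hom_{J_k}(\sigma_k,\pi')$ is $s(\Sigma)$ if $\pi'$ is a twist of $\pi$ by a character of $G/H$, and $0$ otherwise.
\item For each additive system $\theta$ there is a homomorphism $\theta^D$ on $\R(\G)$ such that, for all $\Sigma$, we have $\theta^D(\bar\Sigma)=\sum_kc_k\,\theta_{J_k}(\overline{\sigma_k\otimes V})$.
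\end{enumerate}
\end{prop}

\begin{proof}
Let $f$ be a pseudo-coefficient of $\pi^\vee$. By \cite[Lemma I.3.1]{HT01}, its orbital integral $O_s(f)$ at a semi-simple element $s$ is zero unless $s$ is elliptic. In the elliptic case it equals $b(s)\tr\pi_D(s_D)$, where $s_D\in\G$ corresponds to $s$ and $b(s)$ does not depend on $\pi$.

The union of the compact open subgroups of $G$ is open, closed and invariant, and it contains the elliptic elements. Restricting $f$ to it changes no semi-simple orbital integral, hence no trace. Then $f1_H$ is a finite sum of functions supported on compact open subgroups of $H$. Average each of them under conjugation by its subgroup, and expand in irreducible characters. We obtain a function
\[
\sum_kc_k\vol(J_k)^{-1}\,1_{J_k}\tr\sigma_k
\]
with the same traces and orbital integrals as $f1_H$. Since $1_H$ is the mean of the characters of $G/H$, taking the trace on $\pi'^\vee$ gives (1).

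Call an element $p$-regular if it has finite order prime to $p$. Such elements lie in $H$. Brauer characters identify $\R(J)\otimes\bar\Q_p$ with the class functions on the $p$-regular elements of $J$. For $s\in J$ $p$-regular, let $1^J_s$ be the indicator function of its class and $J_s$ its centralizer. If $s\in J'\subset J$, then $1_s^{J'}$ induces to $[J_s:J'_s]1_s^J$. So the element $c(s)=\vol(J_s)\theta_J(1^J_s)$ does not depend on $J$, and depends only on the $G$-conjugacy class of $s$. Here we use the Haar measures on centralizers that define the $O_s$.

For a class function $\phi$ on $J$, we have $O_s(1_J\phi)=\vol(J)\sum_{s'}\phi(s')/\vol(J_{s'})$, where $s'$ runs over the classes of $J$ that are $G$-conjugate to $s$. Hence
\[
\sum_kc_k\theta_{J_k}(\overline{\sigma_k\otimes V})
=\sum_sc(s)\,O_s(f)\tr V(s)
=\sum_{s\text{ elliptic}}c(s)\,b(s)\tr\Sigma(s_D),
\]
with $s$ running over the $p$-regular classes of $G$. The last sum is finite, and is a linear function of the Brauer character of $\bar\Sigma$.
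\end{proof}

\section{Families of semi-stable representations}\label{local}

\subsection{Statement}\label{statement}
Let $\rho$ and $\rho'$ be generic de Rham representations of open subgroups of $G_K$, of the same weight. We write $\rho\approx\rho'$ if, for all large enough $L$, their restrictions to $G_L$ lie on the same irreducible component of the semi-stable framed deformation ring of the trivial representation. This is a variant of the relation $\sim$ of \cite{BLGGT}; see also \cite{Die}. It is transitive because generic points are regular.

Let $A$ be a geometrically integral affinoid algebra. Consider a continuous representation $G_L\to\GL_n(A)$ whose specializations are generic, semi-stable and of fixed weight. They are all equivalent for $\approx$. Indeed, an open subgroup maps to $1+pM_n(A^\circ)$, which gives a map from the semi-stable deformation ring to $A$. In particular, $\approx$ is not affected by a change of basis or by an unramified twist.

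\begin{theo}\label{connect}
Let $\rho$ and $\rho'$ be generic de Rham representations of the same weight. Suppose that their Weil--Deligne representations are Frobenius semi-simple and become isomorphic over a finite extension. Then $\rho\approx\rho'$.
\end{theo}

The proof takes up the rest of this section. After twisting and enlarging $K$, we may assume the following. Both representations are semi-stable representations of $G_K$ with trivial reduction. Their Hodge--Tate weights are $0\leq\mu_{\kappa,1}<\dots<\mu_{\kappa,n}\leq h$, with $h\geq1$. The maximal unramified subfield $K_0$ has degree $f\geq2$ over $\Q_p$. The contravariant $(\varphi,N)$-modules of $\rho$ and $\rho'$ are the same module $\DD$. Let $X_\DD$ be the matrix of $\varphi$ in a basis of $\DD$ over $K_0\otimes E$.

\subsection{Admissible matrices}
Put $B=B^+_{\max}$ and $B_h=B^+_{dR}/t^h$. These are Banach algebras over $\Q_p$. We use three facts (see \cite[III.3]{Col98} and \cite{Col12}):
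\begin{itemize}
\item the sequence $0\to\Q_pt^h\to B^{\varphi=p^h}\to B_h\to0$ is exact;
\item if $x\in B$ and all the $\varphi^k(x)$, $k\geq0$, vanish in $B_h$, then $x\in t^hB$;
\item $\bar K$ is dense in $B_h$.
\end{itemize}
For a reduced affinoid $E$-algebra $A$, a subscript $A$ on these rings denotes $\hat\otimes_{\Q_p}A$. This operation preserves exact sequences of Banach spaces, so the first two facts hold with coefficients in $A$.

We work with row vectors. Let
\[
U_A=\{y\in B_A^n:\varphi(y)=yX_\DD\}=U_E\hat\otimes_EA.
\]
Let $\Xi_A\subset B_{h,A}^n$ be the row span of the diagonal matrix whose $\kappa$-component has entries $t^{\mu_{\kappa,j}}$. For $g\in\GL_n(B_{h,A})$ define
\[
\Psi_g:U_A\to B^n_{h,A}/\Xi_A,\qquad y\mapsto yg^{-1}.
\]
We call $g$ \emph{admissible} if there is a continuous $A$-linear map $l:U_A\to A^n$ such that $(l,\Psi_g)$ is an isomorphism of Banach modules. This condition is open in $g$ and is preserved by specialization.

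Declare any two specializations of an admissible matrix over a geometrically integral affinoid algebra to be \emph{linked}, and take the equivalence relation that this generates.

\begin{lemm}\label{trivial}
Let $g$ be admissible over $E$. Let $\gamma\in\GL_n(B_{h,E})$ stabilize $\Xi_E$, and let $\gamma'\in\mathrm{Aut}(\DD,\varphi)$. Then $g$ and $\gamma g\gamma'$ are linked.
\end{lemm}

\begin{proof}
Consider $(1+x(\gamma-1))\,g\,(1+x(\gamma'-1))$. Modulo $t$, its determinant has finitely many zeros, and they differ from $0$ and $1$. Remove from the closed unit disc small open discs around these zeros and their conjugates. On the remaining connected affinoid the matrix is invertible, and it is admissible because its outer factors induce automorphisms of the target and source of $\Psi_g$.
\end{proof}

Fix a compatible system $\varpi_K^\flat$ of $p$-power roots of $\varpi_K$. Setting $\log[\varpi_K^\flat]=0$ identifies $\Hom_{K_0\otimes E,\varphi,N}(\DD,B[\log[\varpi_K^\flat]]\otimes E)$ with $U_E$. This gives a continuous action of $G_K$ on $U_E$. It also gives a unipotent matrix $\eta\in\GL_n(B_{h,E})$ such that the natural equivariant map to $B_{h,E}^n$ is $y\mapsto y\eta$.

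Call $g$ \emph{algebraic} if $g\eta\in\GL_n(L\otimes_{\Q_p}A)$ for some finite $L/K$. Then $\Xi_Ag\eta$ is the module of filtered maps for a filtration on $L\otimes_{K_0}\DD\otimes_EA$ with jumps $\mu$. If $g$ is also admissible, $\ker\Psi_g$ is a continuous representation of $G_L$ on $A^n$. Its fiber at each point is the contravariant $V_{st}$ of the corresponding filtered module. This module has $t_H=t_N$ and finite-dimensional $V_{st}$, so it is admissible in Fontaine's sense \cite[\S4 and Th\'eor\`eme A]{CF}. Thus all the fibers are semi-stable, with weights $\mu$ and $(\varphi,N)$-module induced by $\DD$.

\begin{prop}\label{approx}
If two algebraic admissible matrices are linked, the corresponding representations are equivalent for $\approx$.
\end{prop}

\begin{proof}
We have a chain of admissible matrices $g_k$ over algebras $A_k$, with distinct points $x_k,y_k$ such that $g_k(y_k)=g_{k+1}(x_{k+1})$. We may take these points to be $E$-rational. By the density of $\bar K$, we can approximate each of these common values by an algebraic matrix. We leave the two ends of the chain unchanged.

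In the same way, approximate each $g_k$ by an algebraic matrix over $A_k$. Using a function of $A_k$ equal to $0$ at $x_k$ and $1$ at $y_k$, correct this matrix so that it takes the chosen values at $x_k$ and $y_k$. If the approximations are close enough, the new matrices are admissible. They give a chain of families as in Paragraph \ref{statement}.
\end{proof}

\subsection{Breuil--Kisin modules}
Let $Q(u)$ be the minimal polynomial of $\varpi_K$ over $K_0$. Let $R$ be a complete local noetherian $\O$-algebra with finite residue field. A \emph{Kisin matrix} over $R$ is a matrix $X\in M_n((\O_{K_0}\otimes R)[[u]])$ that divides $Q^h$. It is a family $(X_i)_{i\in\Z/f}$ indexed by the embeddings of $K_0$, and $\varphi(X)_i=X_{i-1}(u^p)$. We write $\kappa\mid i$ if $\kappa$ extends the $i$-th embedding. A change of basis replaces $X$ by $C^{-1}X\varphi(C)$. We speak of an isogeny if $C$ is only invertible after inverting $p$.

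A Kisin matrix over $\O$ is \emph{good} if it satisfies two conditions.
\begin{itemize}
\item For $\kappa\mid i$, the elementary divisors of $X_i$ at $u=\kappa(\varpi_K)$ have exponents $\mu_\kappa$.
\item $\varphi^f$ has the same characteristic polynomial for $X(0)$ as for $X_\DD$.
\end{itemize}
By \cite[\S\S1.2, 1.3, 2.1]{Kis06}, the Breuil--Kisin modules of $\rho$ and $\rho'$ have good matrices $X_\rho$ and $X_{\rho'}$.

\begin{prop}\label{class}
To each good $X$ one can attach a class $[X]$ of linked admissible matrices, with the following properties.
\begin{enumerate}
\item $[X]$ is unchanged by an isogeny. It is also unchanged if we replace $K$ by $K(\varpi_K^{1/k})$ and $X(u)$ by $X(u^k)$.
\item $[X_\rho]$ contains an algebraic matrix giving $\rho$, and likewise for $\rho'$.
\item Let $R$ be $\O$-flat with residue field $\F$, and normal after every finite extension of $\O$. Let $X$ be a Kisin matrix over $R$ whose good points form a Zariski open subset of the generic fiber. Then $[X_x]$ does not depend on the good point $x$.
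\end{enumerate}
\end{prop}

\begin{proof}
Let $R$ and $X$ be as in (3); the case $R=\O$ will give the definition. Let $A$ be the algebra of a connected affinoid open subset of the good locus in the rigid generic fiber. We construct an admissible matrix locally on $A$. Map $u$ to $[\varpi_K^\flat]\in A_{\inf}$.

\emph{The period matrix.} \'Etale $\varphi$-modules over $W(\mathbb C_p^\flat)$ are trivial. Working modulo the powers of $\mathfrak m_R$, we find $Y_0\in\GL_n(W(\mathbb C_p^\flat)\hat\otimes R)$ with $\varphi(Y_0)=Y_0X$. The sequence $\varphi^k(Y_0)$ is bounded modulo each power of $\mathfrak m_R$, so $Y_0$ has entries in $A_{\inf}\hat\otimes R$.

Choose $\mathfrak t\in A_{\inf}$, non-zero modulo $p$, with $\varphi(\mathfrak t)=Q\mathfrak t$. It is a unit multiple of $\varphi^{-1}([\epsilon]-1)$, where $t=\log[\epsilon]$. So $\mathfrak t$ is invertible in $B_h$, and $\varphi(\mathfrak t)$ divides $t$ in $B$. The matrix $Y_0'=\mathfrak t^hY_0^{-1}$ satisfies $\varphi(Y_0')=Q^hX^{-1}Y_0'$, so it too has entries in $A_{\inf}\hat\otimes R$. In particular $Y_0$ is invertible over $B_{h,A}$.

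By \cite[Lemma 2.2]{Kis08} there is a unique matrix $\Omega$ on the open unit disc over $K_0\otimes A$ with $\Omega(0)=1$ and $X\varphi(\Omega)=\Omega X(0)$. This equation shows that $\Omega$ is invertible for $|u|<|\varpi_K|$. Hence $\varphi(\Omega)$ is invertible for $|u|\leq|\varpi_K|$, and so over $B_A$. Put
\[
Y_1=Y_0\Omega=\varphi(Y_0)\varphi(\Omega)X(0)^{-1}.
\]
It divides $t^h$ in $M_n(B_A)$ and satisfies $\varphi(Y_1)=Y_1X(0)$.

\emph{Making the Frobenius constant.} Consider the $\varphi$-module over $K_0\otimes A$ with matrix $X(0)$. The characteristic polynomial of $\varphi^f$ is constant, so $\varphi^f$ has a Jordan decomposition over $A$. Write $\exp(f\mathfrak n)$ for its unipotent part, and put $\varphi_s=\varphi\exp(-\mathfrak n)$. Locally on $A$ the eigenspaces of $\varphi_s^f$ are free, and the module with Frobenius $\varphi_s$ is isomorphic to $\DD\otimes_EA$.

Choose $\ell\in W(\bar\F_p)$ with $\varphi(\ell)=\ell-1$. Then $\varphi\circ\exp(\ell\mathfrak n)=\exp(\ell\mathfrak n)\circ\varphi_s$. We thus find, locally on $A$, a matrix $C\in\GL_n(W(\bar\F_p)\otimes A)$ with $X(0)\varphi(C)=CX_\DD$. The matrix $Y=Y_1C$ has its rows in $U_A$, and there is $Y'\in M_n(B_A)$ with $YY'=Y'Y=t^h$.

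The row span of $Y$ in $B^n_{h,A}$ is that of $X\varphi(\Omega)X(0)^{-1}C$. The algebra $A$ is reduced and the elementary divisors of $X$ are constant. So, locally on $A$, we can write $X=g_1(u-\varpi_K)^\mu g_2$ with $g_1,g_2$ invertible over $(K\otimes A)[[u-\varpi_K]]$. Hence the row span of $Y$ is $\Xi_Ag$ for some $g\in\GL_n(B_{h,A})$.

\emph{This $g$ is admissible.} If $y\in\ker\Psi_g$, then $yY'$ has entries in $B_A^{\varphi=p^h}$ and vanishes in $B_{h,A}^n$. So $yY'\in t^hA^n$, and $\ker\Psi_g=A^nY$.

Let $w\in B^n_{h,A}$, and lift $wY'$ to a vector $b$ with entries in $B_A^{\varphi=p^h}$. Then $\varphi(bY)=p^hbYX_\DD$, and $bY$ vanishes in $B_{h,A}^n$. Hence $bY=t^hy$ with $y\in U_A$, and $(y-w)Y'=0$ in $B^n_{h,A}$. Lifting this to $B_{2h,A}$ and multiplying by $Y$ shows that $y-w$ is in the row span of $Y$. So $\Psi_g$ is surjective. It has a continuous section, because its target is obtained from an $E$-Banach space by extension of scalars.

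\emph{Conclusion.} For $R=\O$, define $[X]$ to be the class of $g$. By Lemma \ref{trivial} it does not depend on the choices. An isogeny multiplies $Y_1$ by its value at $u=0$, and the substitution in (1) leaves $Y_1$ unchanged. This gives (1).

For $X_\rho$, the rows of $Y$ form a basis of the subspace $\rho\subset U_E$, by \cite[Proposition 2.1.5]{Kis06} and its proof. By the de Rham comparison isomorphism, the rows of $Y\eta$ span the module of filtered maps. This gives (2).

In (3), the rigid generic fiber is normal and geometrically connected \cite[\S7]{dJ}. The same is then true of a non-empty Zariski open subset. We have shown that $[X_x]$ is constant on the members of an admissible covering of this subset.
\end{proof}

\subsection{Local models with fixed characteristic polynomial}
Put $\mu_i=\sum_{\kappa\mid i}\mu_\kappa$ and $m_{i,j}=\mu_{i,1}+\dots+\mu_{i,j}$. Consider the projective $\O$-scheme whose $R$-points are the $R[u]$-modules $Q_i^hR[u]^n\subset\Lambda_i\subset R[u]^n$ with quotient locally free over $R$. Let $M_i$ be the closure in it of the locus, in characteristic $0$, where the exponents are the $\mu_\kappa$. Its generic fiber is a product of Schubert varieties, so it is normal. By \cite[Theorem 1.1 and \S2.3]{Lev}, its special fiber is the reduced Schubert variety attached to $\mu_i$, and is Cohen--Macaulay.

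Let $\M$ classify the families $(\Lambda_i,X_i)$ with $\Lambda_i\in M_i$ and $X_i$ a polynomial matrix of degree at most $(h+1)\deg Q$, whose columns lie in $\Lambda_i$ and generate $\Lambda_i/uQ_i\Lambda_i$. It is open in a vector bundle over $\prod M_i$. On $\M$ the matrix $\wedge^jX_i$ is divisible by
\[
\prod_{\kappa\mid i}(u-\kappa(\varpi_K))^{\mu_{\kappa,1}+\dots+\mu_{\kappa,j}},
\]
because this holds on the generic fiber. Call the quotient $X_i^{[j]}$, and put
\[
T_j=\tr\big(X_f^{[j]}(0)\cdots X_1^{[j]}(0)\big),\qquad1\leq j\leq n.
\]
These expressions also make sense for the power series matrices above, and are invariant under change of basis. Let $\alpha_j=T_j(X_\rho)\in\O$. Let $\M'\subset\M$ be defined by $T_j=\alpha_j$ for all $j$. In characteristic $0$ this is the condition on the characteristic polynomial.

\begin{prop}\label{normal}
The complete local rings of $\M'$ at the closed points of its special fiber are normal and $\O$-flat. The good points are open and dense in their generic fibers.
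\end{prop}

\begin{proof}
Let $\Delta_j$ be the $j$-th leading principal minor on $\GL_n$, and let $I\subset\{1,\dots,n-1\}$. The locus where $\Delta_j=0$ for all $j\in I$ is the union of the opposite Bruhat cells indexed by the permutations that involve every simple reflection $s_j$, $j\in I$. The maximal such cells are indexed by the products of these $s_j$ in some order. In such a product, replace $s_j$ by the block $\left(\begin{smallmatrix}x_j&1\\1&0\end{smallmatrix}\right)$. Then $\Delta_j=\pm x_j$. So the locus has pure codimension $|I|$ and is generically reduced.

The same therefore holds for the functions $t_j=\prod_i\Delta_j(h_i)$ on $\GL_n^f$. Multiplying $h_1$ by diagonal matrices rescales the $t_j$ independently. Hence any $k$ of the $n$ equations $t_j=\bar\alpha_j$ define a generically reduced subscheme of pure codimension $k$.

Stratify $\M_\F$ by the elementary divisors $\nu=(\nu_i)$ of $X$. Let $I_\nu$ be the set of $j$ such that $\nu_{i,1}+\dots+\nu_{i,j}>m_{i,j}$ for some $i$. The stratum of $\nu$ has codimension
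\[
2\sum_{i,j}(\nu_{i,1}+\dots+\nu_{i,j}-m_{i,j})\geq2|I_\nu|.
\]
It is an orbit $X_i=g_iu^{\nu_i}g_i'$ of a truncated loop group, and the orbit map is faithfully flat. If $j\notin I_\nu$, then $\nu_{i,j}\leq\mu_{i,j}<\mu_{i,j+1}\leq\nu_{i,j+1}$ for $j<n$. So $X_i^{[j]}(0)$ has rank one, and $T_j=t_j$ for $h_i=g'_i(0)g_{i-1}(0)$.

Thus $\M'_\F$ meets the stratum in codimension at least $2|I_\nu|+n-|I_\nu|$ in $\M_\F$. It follows that $\M'_\F$ has pure codimension $n$, with generic points in the open stratum, and that it is generically reduced. As $\M_\F$ is Cohen--Macaulay, $(\varpi,T_1-\alpha_1,\dots,T_n-\alpha_n)$ is a regular sequence. So along its special fiber $\M'$ is flat and Cohen--Macaulay, and this fiber is reduced.

In characteristic $0$, $u$ and $Q_i$ are coprime. Hence $\M_E$ is the product of $\GL_n^f$, with coordinates $X_i(0)$, and of a scheme smooth over $\prod M_{i,E}$. The fibers of the characteristic polynomial on $\GL_n$ are normal by Kostant's theorem. So $\M'_E$ is normal, with open dense good locus. Serre's criterion and excellence finish the proof.
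\end{proof}

\subsection{Proof of Theorem \ref{connect}}
For $\delta=(\delta_i)\in(\Z^n)^f$ and $I\subset\{1,\dots,n\}$, put $\delta_i(I)=\sum_{a\in I}\delta_{i,a}$. The diagonal matrix $u^\delta$ lies in $\M_\F$ exactly when
\begin{equation}\label{polytope}
\delta_i(I)\geq m_{i,|I|}\quad\text{for all $i$ and $I$, with equality if $|I|=n$.}
\end{equation}
Call $\delta$ a \emph{shape} if $u^\delta$ lies in $\M'_\F$.

\emph{Step 1: each shape defines a class.} By Proposition \ref{normal}, every point of $\M'_\F$ has a good lift. Let $X$ and $X'$ be good lifts of $u^\delta$. By Weierstrass division they differ from points of $\M'$ by $\varpi uQ^{h+1}C$ and $\varpi uQ^{h+1}C'$, with $C,C'$ integral. So both are specializations of
\[
X^{\mathrm{univ}}+uQ^{h+1}(xC+x'C')\quad\text{over}\quad\hat\O_{\M',u^\delta}[[x,x']].
\]
By Proposition \ref{class}(3), $[X]=[X']$. We denote this class by $[\delta]$. It is unchanged if all the $\delta_i$ are permuted in the same way. It is also unchanged if we pass to $K(\varpi_K^{1/k})$, which multiplies $\delta$ and the $m_{i,j}$ by $k$. We call this \emph{scaling}.

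Suppose that the reduction of a good $X$ is triangular with diagonal $u^\delta$. Conjugate $X$ by $\mathrm{diag}(c,c^2,\dots,c^n)$, where $c$ has a small valuation of the appropriate sign. This gives an isogenous matrix with reduction $u^\delta$. So $\delta$ is a shape and $[X]=[\delta]$.

This applies to $X_\rho$ and $X_{\rho'}$. Indeed, as the residual representations are trivial, their reductions have the form $C^{-1}\varphi(C)$ with $C_i\in\GL_n(\F((u)))$. By the Iwasawa decomposition, a change of basis makes $C$ triangular with powers of $u$ on the diagonal. By Propositions \ref{approx} and \ref{class}(2), it remains to show that all shapes have the same class.

\emph{Step 2: moves.} Let $(\mathbf e_a)$ be the standard basis of $\Z^n$. Fix $i$ and $a\neq b$. The corresponding \emph{move} subtracts $\mathbf e_a-\mathbf e_b$ from $\delta_i$ and adds $p(\mathbf e_a-\mathbf e_b)$ to $\delta_{i+1}$. Suppose that $\delta$ is a shape and that the result $\delta'$ satisfies \eqref{polytope}. We claim that $\delta'$ is a shape and that $[\delta']=[\delta]$.

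Let $C_i=1+u^{-1}E_{ba}$, where $E_{ba}$ is an elementary matrix, and let the other components of $C$ be $1$. Put $\bar X=C^{-1}u^\delta\varphi(C)$. In the $(a,b)$-blocks of $\bar X_i$ and $\bar X_{i+1}$, the least valuations of an entry are
\[
\min(\delta_{i,a}-1,\delta_{i,b})\quad\text{and}\quad\min(\delta_{i+1,a},\delta_{i+1,b}-p).
\]
So each of these two matrices has the elementary divisors of the same component of $u^\delta$ or of $u^{\delta'}$. Moreover $\bar X$ is triangular with diagonal $u^\delta$, so $T_j(\bar X)=T_j(u^\delta)$. Hence $\bar X\in\M'_\F$, and a good lift has class $[\delta]$. The identity
\[
\begin{pmatrix}1&0\\u^{-1}&1\end{pmatrix}
=\begin{pmatrix}u&1\\0&u^{-1}\end{pmatrix}\begin{pmatrix}0&-1\\1&u\end{pmatrix}
\]
shows that, in another basis, $\bar X$ is triangular with diagonal $u^{\delta'}$. This proves the claim.

\emph{Step 3: leaving the boundary.} Say that $I$ is \emph{tight at $i$} if equality holds in \eqref{polytope}. If $I$ is tight, $a\in I$ and $b\notin I$, then $\delta_{i,a}\leq\mu_{i,|I|}<\mu_{i,|I|+1}\leq\delta_{i,b}$. So the sets tight at $i$ form a chain. Write $b\prec_ia$ if one of them contains $b$ but not $a$. This relation determines the chain.

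If the chains are not all equal then, going round $\Z/f$, we find $i,a,b$ such that $b\prec_ia$ holds and $b\prec_{i+1}a$ does not. Scale by some $k>p$ and apply the corresponding move. No tight sum decreases, at least one increases, and the other inequalities remain strict. Repeating this, we may assume that the chain does not depend on $i$.

\emph{Step 4: joining two shapes.} The value $T_j(u^\delta)$ is $1$ if some set of size $j$ is tight at every $i$, and $0$ otherwise. So the sizes of the sets in the chain are determined by the $\bar\alpha_j$. Given two shapes $\delta,\delta'$ as in Step 3, we may therefore assume, after a permutation, that they have the same chain.

Consider the real solutions of \eqref{polytope} with exactly these tight sets at every $i$. They form a convex open subset of an affine space. The direction of this space is spanned by the moves with $a,b$ not separated by the chain, because $(\nu_i)\mapsto(p\nu_{i-1}-\nu_i)$ is invertible over $\Q$. After scaling, $\delta'-\delta$ is the sum of a finite sequence of such moves.

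Scale again by a large $k$, and repeat this sequence $k$ times. The path from $k\delta$ to $k\delta'$ stays at bounded distance from the segment joining them. The distance from this segment to the boundary grows linearly with $k$. So \eqref{polytope} holds along the path, and $[\delta]=[\delta']$ by Step 2.\qed

\section{Automorphic forms on unitary groups}\label{global}

In this section $p\nmid n$.

\subsection{Global setting}
Here \emph{automorphic} means attached to a regular algebraic conjugate self-dual cuspidal representation of $\GL_n$. A \emph{global datum} consists of the following.
\begin{itemize}
\item A CM field $F$, with $F/F^+$ unramified at all finite places and split above $p$.
\item A representation $\bar r:G_F\to\GL_n(\F)$ with $\bar r(G_{F(\zeta_p)})$ adequate, having an automorphic lift that is unramified outside $p$ and potentially diagonalizable above $p$.
\item A non-empty finite set $S_a$ of places $v\nmid p$ of $F^+$, split in $F$, with $Nv\not\equiv1\pmod p$ and $\bar r(\mathrm{Frob}_v)$ scalar.
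\end{itemize}
For each place $v\mid p$ of $F^+$ choose a place of $F$ above it, with completion $K_v$. For a lift $r$ of $\bar r$, put $\rho_v=r|_{G_{K_v}}\otimes\eps^{n-1}$.

For any $\bar\rho$ there is a global datum with $K_v\simeq K$ and $\bar\rho_v\simeq\bar\rho$ for all $v\mid p$. This is \cite[Corollary A.7]{EG14} and its proof. Its hypothesis, the existence of a potentially diagonalizable lift of regular weight, holds by \cite[Theorem 6.4.4]{EG23}. The set $S_a$ comes from the Chebotarev theorem, since this construction gives $\zeta_p\notin\bar F^{\ker\mathrm{ad}\,\bar r}$.

Let $F'^+/F^+$ be a totally real solvable extension, split at $S_a$ and linearly disjoint from $\bar F^{\ker\bar r}(\zeta_p)$. Restriction gives a global datum over $F'=FF'^+$. We call a tower of such extensions \emph{suitable}. The completions above $p$ can be made as large as we wish \cite[Lemma 4.1.2]{CHT}.

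\subsection{Modular forms}
Let $R_F$ be the universal polarized deformation ring of $\bar r$, with the multiplier of the given automorphic lift, for deformations unramified outside $p$. All lifts are unramified at $S_a$. For an automorphic point $x$ of $R_F$, put
\[
\pi_x=\otimes_{v\mid p}\LL^{-1}(\WD(\rho_{x,v})^{F\text{-ss}}).
\]
This is an essentially tempered representation of $G_p=\prod_v\GL_n(K_v)$ \cite[Theorem 2.1.1]{BLGGT}, \cite{Car}.

Take the definite unitary group for $F/F^+$ that is quasi-split at all finite places. Fix a torsion-free principal congruence level at $S_a$, and hyperspecial level at the other places prime to $p$. Let $M_0$ be the Pontryagin dual of the $\bar r$-part of the space of modular forms with coefficients in $E/\O$ and infinite level at $p$. It is finite projective over $\O[[J]]$ for every compact open $J\subset G_p$.

By base change and multiplicity one \cite[Th\'eor\`emes 5.4, 5.9]{Lab}, and local-global compatibility \cite{Car}, the $V_\lambda$-locally algebraic vectors in the Banach space dual to $M_0$ are, over $\bar\Q_p$,
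\begin{equation}\label{classical}
\bigoplus_x(\pi_x\otimes V_\lambda)^{\oplus c}.
\end{equation}
Here $x$ runs over the automorphic points of weight $\lambda=(\lambda_v)$. The integer $c>0$ is the dimension of the invariants at $S_a$ in an unramified principal series. It does not depend on $x$ or $\lambda$.

\subsection{Patching}
We use the patched module of \cite[\S2]{CEGGPS}, with infinite level at all places above $p$ as in \cite[Th\'eor\`eme 3.5]{BHS}. The construction gives:
\begin{enumerate}
\item a power series ring $R_\infty$ over $\hat\otimes_{v\mid p}R^\square(\bar\rho_v)$, a power series ring $S_\infty$ over $\O$ with augmentation ideal $\mathfrak a$, a map $S_\infty\to R_\infty$, and a surjection $R_\infty/\mathfrak a\to R_F$;
\item an $R_\infty[G_p]$-module $M_\infty$, finite projective over $S_\infty[[J]]$ for $J$ compact open, with $M_\infty/\mathfrak a=M_0$.
\end{enumerate}
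For a representation $\sigma$ of $J$, write $M(\sigma)=M\otimes_{\O[[J]]}\sigma$. Let $\sigma$ be a lattice in the tensor product of a finite-dimensional smooth representation with $V_\lambda$. Then $M_\infty(\sigma)$ is finite free over $S_\infty$. It is patched from spaces of classical forms of fixed weight and fixed level at $p$. So, for $L=(L_v)$ large, $R_\infty$ acts on it through the quotient $R_\infty^{\lambda,L}$ defined by the rings $R^{\lambda_v,L_v}$, as in \cite[Lemma 4.17]{CEGGPS}. This quotient is equidimensional of the same dimension as $S_\infty$.

The irreducible components $\CC$ of $\spec R_\infty^{\lambda,L}$ correspond to the families $(\CC_v)$ of local components. We call $\CC$ \emph{automorphic} if it contains an automorphic point of $R_F$.

\begin{lemm}\label{rank}
Let $M$ be a direct summand of the $R_\infty$-module $M_\infty(\sigma)$. If $\CC$ contains the automorphic point $x$, the generic rank of $M$ on $\CC$ is the dimension of the fiber of $M/\mathfrak a$ at $x$. If $\CC$ is not automorphic, this rank is $0$.
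\end{lemm}

\begin{proof}
The module $M$ is maximal Cohen--Macaulay and $x$ is a regular point, so $M$ is free at $x$. If the rank is not zero, then $\CC$ is finite over $\spec S_\infty$ and of the same dimension. So it has a point above the prime $\mathfrak a$. This point is in the support of $M_0(\sigma)[1/p]$, hence is automorphic.
\end{proof}

\subsection{Automorphic components}
We use the method of Khare and Wintenberger. Let $R_{F,\CC}$ be the quotient of $R_F$ defined by the local conditions $\CC_v$. It has dimension at least $1$ \cite[Proposition 1.5.1]{BLGGT}. So it has a point in characteristic $0$ whenever it is finite over $\O$.

\begin{prop}\label{lift}
Let $\rho_v$ be a point of $\CC_v$ that is generic in the sense of Paragraph \ref{defrings}. Suppose that over a suitable extension $F'$ there is an automorphic point $x'$ with $\rho_{x',w}\approx\rho_v$ for all $w\mid v\mid p$. Then $\CC$ is automorphic.
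\end{prop}

\begin{proof}
After enlarging $F'$, restriction maps each $\CC_v$ into the unique component $\CC'_w$ through $\rho_{x',w}$. By Lemma \ref{rank}, $\CC'$ lies in the support of some $M_\infty(\sigma)$ over $F'$. Hence $R_{F',\CC'}$ is finite over $\O$, and its points in characteristic $0$ are automorphic. The ring $R_{F,\CC}$ is finite over $R_{F',\CC'}$ \cite[Lemma 1.2.3]{BLGGT}. So it has a point in characteristic $0$, which is automorphic by solvable descent \cite[Lemma 2.2.2]{BLGGT}.
\end{proof}

\begin{prop}\label{ordinary}
Suppose that $\bar\rho_v$ and $\omega$ are trivial on every $G_{K_v}$, and that each $\CC_v$ contains a semi-stable ordinary point. Then $\CC$ is automorphic.
\end{prop}

\begin{proof}
Each $\bar\rho_v$ lifts to $1\oplus\eps\oplus\dots\oplus\eps^{n-1}$. By \cite[Theorem A.4.1]{BLGG}, which produces automorphic lifts on prescribed potentially diagonalizable components, $\bar r$ has an ordinary automorphic lift. All points of $\CC_v[1/p]$ are ordinary \cite[\S3.3]{Ger}. By the ordinary finiteness and automorphy lifting theorems \cite[Theorems 10.2 and 9.1]{Tho}, $R_{F,\CC}$ is finite over $\O$ and its points in characteristic $0$ are automorphic.
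\end{proof}

\section{Proof of the main theorem}\label{proof}

\subsection{Reductions}\label{reductions}
Theorem \ref{main} is invariant under unramified twists, so we may assume that $z\in1+\mathfrak m_{R^\square}$. Both sides vanish unless $\psi_\Sigma(\varpi_K)$ reduces to $1$. A small twist changes neither $\bar\Sigma$ nor $Z(\Sigma)$, as it acts trivially on $R^\square/\varpi$. So we need only consider types trivial on $\varpi_K$. It suffices to prove that for any finite family of these,
\begin{equation}\label{relation}
\sum_ia_i[\bar\Sigma_i]=0\quad\Longrightarrow\quad\sum_ia_iZ(\Sigma_i)=0.
\end{equation}
Until Paragraph \ref{pdivn} we assume $p\nmid n$. We keep $H$ and $s(\Sigma)$ in the notation, so that the arguments can be used again there.

\subsection{Two additive systems}\label{systems}
Take a global datum such that $\omega^{-n(n-1)/2}\det\bar\rho_v$ is trivial on $\varpi_v$ for all $v\mid p$. We use the notation of Paragraph \ref{transferpar}.

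By \eqref{classical}, the eigenvalues of the central element $\varpi_v$ on classical forms reduce to $1$. So $\varpi_v$ is locally unipotent on the dual of $M_0/\varpi$. It therefore acts on $M_0$ and $M_\infty$ through a pro-$p$ group, and its powers with exponents in $\Z_p$ are defined. Let an element $g\in G_p$ with image in $H$ act by
\[
g\prod_v\varpi_v^{-\mathrm{val}_v(\det g_v)/n}.
\]
This defines an action of $H$, commuting with the deformation rings.

Let $J\subset H$ be compact open. The elements of $J$ with unit determinants form a compact open subgroup $J^0$ of $G_p$, on which the action has not changed. Its index in $J$ is prime to $p$. So $M(\sigma)$ is a direct summand of $M(\sigma|_{J^0})$, and is exact in $\sigma$. We obtain two additive systems:
\[
\theta_0(\sigma)=\dim M_0(\sigma),\qquad\theta_\infty(\sigma)=Z(M_\infty(\sigma)),
\]
where the cycle is taken in dimension $\dim S_\infty-1$.

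Let $\Sigma=\otimes\Sigma_v$ be as in Paragraph \ref{transferpar}. Let $\mathcal A(\Sigma)$ be the set of automorphic points $x$ such that each $\rho_{x,v}$ is a small twist of a point of type $\Sigma_v$. Let $\tilde R_\infty(\Sigma)$ be the quotient of $R_\infty$ defined by the $\tilde R(\Sigma_v)$.

\begin{prop}\label{count}
We have
\[
\theta_0^D(\bar\Sigma)=c\,s(\Sigma)\,\#\mathcal A(\Sigma),\qquad
\theta_\infty^D(\bar\Sigma)=c\,s(\Sigma)\sum_\CC Z(\CC_\F),
\]
where $\CC$ runs over the automorphic components of $\spec\tilde R_\infty(\Sigma)$.
\end{prop}

\begin{proof}
The new action on $\pi_x\otimes V_\lambda$ is the restriction to $H$ of a small twist of it. This twist has the form $\pi'_x\otimes V$, with $\pi'_x$ a tempered representation of $G$. Moreover $\pi_x'$ is a twist of $\pi$ by a character of $G/H$ exactly when $x\in\mathcal A(\Sigma)$.

Choose lattices $\sigma_k^\circ$ in the representations $\sigma_k\otimes V$. By \eqref{classical}, the fiber of $M_0(\sigma_k^\circ)$ at $x$ has dimension $c\dim\Hom_{J_k}(\sigma_k,\pi'_x)$. The first formula now follows from Proposition \ref{transfer}.

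The cycle of $M_\infty(\sigma_k^\circ)/\varpi$ is the sum of the $Z(\CC_\F)$, weighted by the generic ranks \cite[Proposition 2.2.13]{EG14}. By Lemma \ref{rank} and Proposition \ref{transfer}, the total coefficient of $\CC$ is $c\,s(\Sigma)$ if $\CC$ meets $\mathcal A(\Sigma)$, and $0$ otherwise. An automorphic point lies on only one component. So by Lemma \ref{twist}(1), the components meeting $\mathcal A(\Sigma)$ are the automorphic components of $\spec\tilde R_\infty(\Sigma)$.
\end{proof}

\subsection{Equality of cycles}\label{equality}
\begin{prop}\label{support}
Every irreducible component $\CC$ of $\spec\tilde R_\infty(\Sigma)$ is automorphic.
\end{prop}

\begin{proof}
Choose $\rho_v\in\CC_v$ which is a small twist of a point of type $\Sigma_v$. Take a suitable extension $F'$ such that $\bar r$ and $\omega$ are trivial at all places above $p$, and such that the local extensions satisfy the hypothesis of Lemma \ref{exists}. We use the system $\theta_0$ over $F'$.

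For $w\mid p$, the Kummer class of $\varpi_w^p$ gives an extension of $1$ by $\eps$. Its $(n-1)$-st symmetric power $\rho_{\mathrm{St}}$ is an ordinary lift of the trivial representation, and its type is the trivial representation $\mathbf1$. By Proposition \ref{ordinary} and Lemma \ref{twist}(1), $\mathcal A(\mathbf1)$ is not empty. Proposition \ref{count} gives $\theta_0^D(\mathbf1)>0$. Applied to products of the types $\Sigma_\gamma$, it also shows that $\theta_0^D$ is non-negative on irreducible representations.

Let $\Sigma'_w$ be given by Lemma \ref{exists}, for the weight and length of $\Sigma_v$, and put $\Sigma'=\otimes\Sigma_w'$. As $\bar\Sigma'$ contains $\mathbf1$, we have $\theta_0^D(\bar\Sigma')>0$. So there is a point $x'\in\mathcal A(\Sigma')$.

Over a large extension, the Weil--Deligne representations of $\rho_v$ and $\rho_{x',w}$ have the form $\mathrm{Sp}_m(\unr(a))^{\oplus n/m}$ and $\mathrm{Sp}_m(\unr(a'))^{\oplus n/m}$. The weights agree, so comparing determinants shows that $a/a'$ is a unit. After an unramified twist, Theorem \ref{connect} gives $\rho_v\approx\rho_{x',w}$. We conclude by Proposition \ref{lift}.
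\end{proof}

We now prove \eqref{relation}. Take a global datum realizing $\bar\rho$, and a place $v_0\mid p$. We may assume that $R(\Sigma_1)\neq0$. Apply Propositions \ref{count} and \ref{support} with $\Sigma_i$ at $v_0$ and $\Sigma_1$ at the other places above $p$. As $\theta_\infty^D$ is additive, we get
\[
\Big(\sum_ia_i\,s(\Sigma_i)\tilde Z(\Sigma_i)\Big)\times\prod_{v\neq v_0}\tilde Z(\Sigma_1)=0.
\]
The exterior product with a non-zero effective cycle is injective, so the first factor is zero. Intersecting it with $z=1$ gives \eqref{relation}, by Lemma \ref{twist}(2). This proves Theorem \ref{main} when $p\nmid n$, and in particular for $n=2$.

\subsection{The case where $p$ divides $n$}\label{pdivn}
Now $p\nmid n+1$. We apply Section \ref{global} in dimension $n+1$ and take ordinary parts. Fix the types in \eqref{relation}. Choose a multiple $b$ of $p-1$ such that $b-1$ exceeds $n-1$ and all their Hodge--Tate weights. Below, $\lambda$ is $0$ or one of their weights, and $\lambda^+=(b-n,\lambda)$.

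\subsubsection{The deformation ring}
Choose an unramified character $\bar\chi$ such that neither $\bar\chi$ nor $\bar\chi\omega^{-1}$ is a constituent of $\bar\rho$. Consider the lifts $\rho^+$ of $\bar\chi\oplus\bar\rho$ that are extensions
\begin{equation}\label{ext}
0\to\eps^b\chi\to\rho^+\to\rho\to0,\qquad\text{$\chi$ an unramified lift of $\bar\chi$.}
\end{equation}
As $\Hom(\bar\chi,\bar\rho)=0$, they are classified by a quotient $R^+$ of $R^\square(\bar\chi\oplus\bar\rho)$. As $H^2(G_K,\bar\rho^\vee\otimes\bar\chi)=0$, the map $\rho^+\mapsto\rho$ makes $R^+$ a power series ring over $R^\square(\bar\rho)$. There is one variable for $\chi$, there are $n$ for the line, and $n+n[K:\Q_p]$ for the cocycle.

Suppose that $\rho$ has weight $\lambda$ and is semi-stable over $L$. The Hodge--Tate weights of $\rho^\vee\otimes\eps^b\chi$ are at least $2$, so $H^1_f=H^1$ for this representation by the Bloch--Kato dimension formula. Hence $\rho^+$ is semi-stable over $L$, of weight $\lambda^+$. Comparing dimensions, $\spec(R^+\otimes_{R^\square}R^{\lambda,L})$ is a union of components of $\spec R^{\lambda^+,L}(\bar\chi\oplus\bar\rho)$. The slope of $\eps^b\chi$ differs by more than $1$ from those of $\rho$. So $\WD(\rho^+)=\WD(\eps^b\chi)\oplus\WD(\rho)$, and $\rho^+$ is generic if $\rho$ is.

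\subsubsection{The modules}
Take a global datum realizing $\bar\chi\oplus\bar\rho$, or a suitable extension of it. Let $P$ be the upper parabolic subgroup with Levi subgroup $\GL_1\times\GL_n$. For $M=M_0$ or $M_\infty$, the Pontryagin dual $M^\vee$ is a union of admissible representations. We form Emerton's $\mathrm{Ord}_P(M^\vee)$ \cite{Eme} at all places above $p$.

In it, take the part on which each $\O_{K_v}^\times\subset\GL_1(K_v)$ acts by $\eps^{b-n}$, and on which $\varpi_v\in\GL_1(K_v)$ has residual eigenvalue $(\bar\chi\omega^{-n})(\varpi_v)$. Let $M^\ord$ be the dual of this part. It has an action of $\prod_v\GL_n(K_v)$, and $M_\infty^\ord/\mathfrak a=M_0^\ord$.

We use the independence of level and of weight in Hida theory (\cite[\S2]{Ger}; for parabolic subgroups, \cite[\S4]{BD} and \cite[\S3]{Hev}), in the following form. Let $\sigma$ be a smooth representation of $\prod_v\GL_n(\O_{K_v})$ on a finitely generated $\O$-module, and let $V_\lambda^\circ$, $V_{\lambda^+}^\circ$ be the standard lattices. Form $M(\sigma\otimes V^\circ_{\lambda^+})$ for the group of integral matrices that lie in $P$ modulo a high power of $p$. Then $M^\ord(\sigma\otimes V_\lambda^\circ)$ is the direct summand of this module on which the normalized Hecke operators of the elements $\mathrm{diag}(\varpi_v,1,\dots,1)$ have the above residual eigenvalues.

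In particular, $\sigma\mapsto M^\ord(\sigma)$ is exact and $M_\infty^\ord(\sigma)$ is finite over $S_\infty$. Lemma \ref{rank} computes the generic ranks of these modules, which do not depend on the choice of lattice.

Let $x$ be an automorphic point of weight $\lambda^+$, with local components $\pi^+$ and $\rho^+$ at $v$. Its contribution to $M_0^\ord$ is given by the part of the twisted Jacquet module $J_P(\pi^+)\otimes\delta_P^{-1}$ on which $\GL_1$ has an eigencharacter $\|\cdot\|^{b-n}\chi$, with $\chi$ as in \eqref{ext}. If this part is not zero, then $\|\cdot\|^b\chi$ occurs in $\WD(\rho^+)$. Its slope is the extreme Hodge slope, so weak admissibility shows that $\rho^+$ has the form \eqref{ext}.

Conversely, suppose that $\rho^+$ has this form. Then $\pi^+$ is irreducibly induced from a character and an essentially tempered representation of $\GL_n(K_v)$, with disjoint supercuspidal supports. By the geometric lemma, the part in question is one copy of $\LL^{-1}(\WD(\rho)^{F\text{-ss}})$.

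Thus \eqref{classical} holds for $M_0^\ord$. The sum is now over the automorphic points of weight $\lambda^+$ that have the form \eqref{ext} at all $v\mid p$, and $\pi_x$ is defined by the quotients $\rho_{x,v}$.

\subsubsection{End of the proof}
Paragraph \ref{systems} now applies to $M_0^\ord$ and $M_\infty^\ord$. We define $\tilde R_\infty(\Sigma)$ by the rings $R^+\otimes_{R^\square}\tilde R(\Sigma_v)$, so it is still a power series ring over $\hat\otimes_v\tilde R(\Sigma_v)$. Proposition \ref{count} holds with the same proof. Its first formula does not involve $R^+$, so it remains valid over an extension where $\bar\chi$, $\bar\rho$ and $\omega$ are trivial.

In the proof of Proposition \ref{support} we make two changes. First, we apply Proposition \ref{ordinary} to the component through $\eps^b\oplus\rho_{\mathrm{St}}$. Its points are ordinary, hence of the form \eqref{ext}. On a dense open subset $N^{n-1}\neq0$. So at every point the Frobenius eigenvalues contain a geometric progression of length $n$, with ratio the order of the residue field. By the gap in the slopes, these are the eigenvalues of $\WD(\rho)$. At an automorphic point $\rho$ is tempered, so it is an unramified twist of a point of type $\mathbf1$. The twist is small because the reduction is trivial. Hence $\mathcal A(\mathbf1)$ is again non-empty, and we obtain $x'\in\mathcal A(\Sigma')$ as before.

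Second, we choose on $\CC_v$ a split point $\eps^b\chi\oplus\rho_v$. Twisting its two summands by unramified characters keeps it generic, so does not change its class for $\approx$. After such twists it has the Weil--Deligne representation of $\rho^+_{x',w}$ over a finite extension. Theorem \ref{connect} and Proposition \ref{lift} then show that $\CC$ is automorphic.

The last argument of Paragraph \ref{equality} now gives \eqref{relation}. This completes the proof of Theorem \ref{main}.\qed

\section{Application}\label{appli}

In this section $n=2$ and $\xi=\unr(-1)$. The types $\Sigma$ and $\xi\Sigma$ correspond to conjugate extended types in the sense of \cite{Roz}.

\subsection{Conjugate extended types}
\begin{theo}\label{difference}
Put $e_0=2[K:\Q_p]+4$ if $\bar\rho$ has scalar image, and $e_0=1$ otherwise. For every type $\Sigma$,
\[
e(R(\Sigma)/\varpi)-e(R(\xi\Sigma)/\varpi)=e_0\sum_\chi\big([\bar\Sigma:\chi]-[\bar\Sigma:\xi\chi]\big),
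\]
where $\chi$ runs over the characters, at most two in number, such that $\bar\rho$ is an extension of $\chi$ by $\chi\omega$. If there is no such character, then $Z(\Sigma)=Z(\xi\Sigma)$.
\end{theo}

\begin{proof}
An irreducible $\gamma$ of dimension $2$ is induced from $\ker\xi$, so $\xi\gamma\simeq\gamma$. By Theorem \ref{main}, only the characters $\chi$ contribute to $Z(\Sigma)-Z(\xi\Sigma)$. It remains to compute $Z_\chi$, and by twisting we may take $\chi=1$.

The points of type $\mathbf1$ are the non-crystalline extensions of $1$ by $\eps$. So $Z_1=0$ unless $\bar\rho$ is an extension of $1$ by $\omega$, which we now assume. Since $H^2(G_K,\O(1))=\O$, the module of cocycles $Z^1(G_K,\O(1))$ is free of rank $k=[K:\Q_p]+2$, and its formation commutes with base change.

Consider the pairs formed by a line and a representation acting by $\eps$ on this line and trivially on the quotient. They form a vector bundle $\O_{\mathbb P^1}(-2)^{\oplus k}$ over $\mathbb P^1_\O$. Its completion along the fiber over $\bar\rho$ gives a scheme projective over $R^\square$. After inverting $p$ the line is unique, so this scheme maps isomorphically to $\spec R(\mathbf1)[1/p]$. Hence $Z_1$ is the push-forward of its special fiber.

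If $\bar\rho$ is not scalar, the line is unique on every deformation. Then $R(\mathbf1)$ is formally smooth and $e(Z_1)=1$. If $\bar\rho$ is scalar, the special fiber maps birationally onto the cone over $\mathbb P^1\times\mathbb P^{k-1}$, embedded in bidegree $(2,1)$. This cone has multiplicity $2k$.
\end{proof}

\subsection{The conjecture of Rozensztajn}
We use the notation of \cite{Roz}. Thus $\G=D^\times/\varpi_K^\Z$ and $\Gamma=\G/(1+\varpi_D\O_D)$. A Hodge--Tate type $w=(n_\kappa,m_\kappa)$ corresponds to the weight $\lambda_\kappa=(n_\kappa+m_\kappa,m_\kappa)$, and $\sigma_w$ is an unramified twist of $V_\lambda$ that is trivial on $\varpi_K$. For a discrete series inertial type $\mathtt t$, the possible choices of $\sigma_\G(\mathtt t)$ are the $\pi_{D,\tau}$ that are trivial on $\varpi_K$ and satisfy $\tau|_{I_K}\simeq\mathtt t$.

\begin{coro}\label{conj}
Conjecture 3.5.13 of \cite{Roz} holds. That is, for any $K$ and any $\bar\rho:G_K\to\GL_2(\F)$ there is a positive linear form $\mu_{\bar\rho}:\R(\Gamma)\to\Z$ with the following property. Let $\mathtt t$ be a discrete series inertial type, $w$ a Hodge--Tate type, $\psi$ a compatible lift of $\bar\psi=\omega^{-1}\det\bar\rho$, and $\mathtt t^+$ a discrete series extended type compatible with $(\mathtt t,\psi)$. Then for one choice of $\sigma_\G(\mathtt t)$,
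\[
e(R^{\square,\psi}(w,\mathtt t^+,\bar\rho)/\varpi)=\mu_{\bar\rho}\big([\overline{\sigma_\G}(\mathtt t)\otimes\overline{\sigma_w}]\big).
\]
If $\bar\rho$ is not exceptional, conjugate extended types give the same multiplicity.
\end{coro}

\begin{proof}
The ring on the left is $R(\Sigma)$, where $\Sigma$ is the type defined by $w$ and $\mathtt t^+$. Its central character is $\psi$. Fix $\alpha$ with $\alpha^2=\bar\psi(\varpi_K)^{-1}$, and put $\mu_{\bar\rho}(\gamma)=e(Z_{\gamma\otimes\unr(\alpha^{-1})})$. Let $a$ be the lift of $\alpha$ with $a^2=\psi(\varpi_K)^{-1}$. Then $\Sigma\otimes\unr(a)$ is trivial on $\varpi_K$, so it equals $\sigma_\G(\mathtt t)\otimes\sigma_w$ for one choice of $\sigma_\G(\mathtt t)$. The two assertions follow from Theorems \ref{main} and \ref{difference}.
\end{proof}

\end{document}
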